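\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ms}{\mathcal{M}}
\newcommand{\Mt}{\widetilde{\mathcal{M}}}
\newcommand{\Ps}{\mathcal{P}}
\newcommand{\Ns}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\sfb}{\mathsf{b}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
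\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[A basis for the cohomology of moduli spaces of bundles]{A basis for the cohomology of moduli spaces of vector bundles: a generalized parabolic approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an explicit basis, made of polynomials in the Atiyah--Bott classes, for the cohomology of the moduli space $\Ms_1(r)$ of stable bundles of rank $r$ and degree $1$ on a curve of genus $g$, for all $r$ and $g$. The basis is indexed by marked subtrees of the Cayley graph of the free group on $g$ generators. The main step, valid in every degree prime to $r$, is an explicit isomorphism between the cohomology of the genus-$g$ moduli space and that of a union of moduli spaces of generalized parabolic bundles on the projective line. In degree $1$ we decompose the latter into cells and compute their classes.
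\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g\ge2$. We write $\Mt_d(r)$ for the moduli space of semistable bundles of rank $r$ and degree $d$ on $C$, and $\Ms_d(r)$ for the subvariety where the determinant is fixed. For coprime $r$ and $d$, a great deal is known about the cohomology of these spaces: the Betti numbers, as alternating sums \cite{HN,AB,Zag2}, a set of generators \cite{AB}, their intersection numbers \cite{JK}, and a complete set of relations \cite{EK}.

None of these results exhibits a \emph{basis}. In rank $2$, bases were found in the 1990s through the work of Baranovsky, King--Newstead, Siebert--Tian and Zagier \cite{Bar,KN,ST,Zag1}, and Kiem \cite{Kiem} gave one for the intersection cohomology $IH^*(\Ms_0(2))$. To our knowledge, there has been no such result in higher rank. The problem has resurfaced in the work of Felisetti and Trapeznikova \cite{FT}. They embed $IH^*(\Ms_0(r))$ in the cohomology of a parabolic moduli space $\Ps_0(r)$, which is a $\PP^{r-1}$-bundle over $\Ms_1(r)$, and ask for a basis in terms of universal classes. For $r>2$, such a basis was missing even for the ambient space $H^*(\Ps_0(r))$.

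In this paper we construct explicit bases of $H^*(\Ms_1(r))$ and $H^*(\Ps_0(r))$ for every rank and genus (Theorem \ref{Thm:main}). Consider the subtrees with $r$ vertices in the Cayley graph of the free group on $g$ generators, up to translation. Each has $2g+2(r-1)(g-1)$ outgoing edges, of which $2g$ are singled out by an ordering of the group. To a subtree and a subset of the remaining outgoing edges we attach, by a closed formula, a homogeneous polynomial in the Atiyah--Bott classes. These polynomials form a basis of $H^*(\Ms_1(r))$. In particular, the Poincar\'e polynomial becomes a sum over trees without cancellation, and
\begin{equation}\label{eq:total}
\dim H^*(\Ms_1(r))=4^{(r-1)(g-1)}\cdot\frac{g}{r\,((g-1)r+1)}\binom{(2g-1)r}{r-1}.
\end{equation}

Bases of this kind usually come from a torus action and a cell decomposition. The space $\Ms_1(r)$ has odd cohomology, so it has no such decomposition, and we first move the problem to genus zero. For $k=(k_1,\dots,k_g)$, let $\Ns_k$ be the moduli space of stable objects consisting of a rank-$r$ bundle $E$ on $\PP^1$ and $k_j$-dimensional quotients of $E_{p_j}\oplus E_{q_j}$ at $g$ pairs of points. For every $d$ prime to $r$ we construct an explicit isomorphism
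\[
\bigoplus_{k}H^{*-\sum_j(r-k_j)^2}(\Ns_k)\ \simeq\ H^*(\Mt_d(r)),
\]
compatible with the even tautological classes and the intersection pairings (Theorem \ref{Thm:iso}). It turns Schur polynomials of the quotients into expressions in the odd Atiyah--Bott classes. The spaces $\Ns_k$ do carry torus actions, and for $d=1$ iterated localization divides them into cells indexed by trees.

\subsection{Remarks}
The objects parametrized by $\Ns_k$ are Bhosle's generalized parabolic bundles \cite{Bh}. The case $k=(r,\dots,r)$ is familiar from the degeneration of $C$ to a nodal curve \cite{NR}; here all values of $k$ are needed. Our comparison of integrals adapts the method of Szenes and Trapeznikova \cite{SzT}, who proved the parabolic Verlinde formula by combining wall-crossing with the Hecke correspondence. Iterated localization is due to Weist \cite{Weist}, and tree-indexed bases for noncommutative Hilbert schemes were found by Reineke and Franzen \cite{Rei,Fr}. The count \eqref{eq:total} was suggested by the formulas of Boden and Nicas \cite{BN} for Lefschetz numbers on $\Ms_d(r)$.

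Two problems are left open. First, we do not construct a basis of the subspace $IH^*(\Ms_0(r))\subset H^*(\Ps_0(r))$, so the question of \cite{FT} is answered only for the ambient space. For intersection cohomology we obtain just a closed formula for the total dimension (Corollary \ref{cor:IH}). Second, although Theorem \ref{Thm:iso} holds in all coprime degrees, the basis covers only $d\equiv1$ and, by duality, $d\equiv-1$ modulo $r$.

\subsection{Contents of the paper}
In \S\ref{S:gpb} we construct the spaces $\Ns_k$ and fix notation. In \S\ref{S:comp} we show that integrals over $\Mt_d(r)$ and $\Ns_k$ can be compared by restricting to direct sums of line bundles. We use this in \S\ref{S:iso} to prove Theorem \ref{Thm:iso}. The cells of $\Ns_k$ and their classes are described in \S\ref{S:cells}. In \S\ref{S:main} we pass to fixed determinant, prove Theorem \ref{Thm:main}, and compare it with known results in low rank.

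\section{Generalized parabolic bundles on the projective line}\label{S:gpb}

\noindent\textbf{Convention:} Cohomology has rational coefficients, and $\Res_u$ is the coefficient of $u^{-1}$ in the expansion at $u=\infty$.

\subsection{Stability}
Fix distinct points $p_1,q_1,\dots,p_g,q_g,o_1,o_2$ of $\PP^1$, and two distinct points of $C$, also denoted by $o_1,o_2$.

\begin{definition}
Let $k\in\{0,\dots,2r\}^g$. A \emph{generalized parabolic bundle} (GPB) $\E$ of rank $r$ and type $k$ consists of a rank-$r$ vector bundle $E$ on $\PP^1$, vector spaces $Q_j$ of dimension $k_j$, and surjections
\[
(\varphi_j,\psi_j)\colon E_{p_j}\oplus E_{q_j}\to Q_j,\qquad j=1,\dots,g.
\]
We put $R\Gamma(\E)=R\Gamma(E)-\sum_jQ_j$ in $K$-theory, and $\chi(\E)=\chi(E)-|k|$, where $|k|=\sum_jk_j$.
\end{definition}

A subsheaf of $E$ becomes a GPB when each $Q_j$ is replaced by the image of its two fibers. To treat both curves at once, we use the word \emph{object} for either a vector bundle on $C$ or a GPB.

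A \emph{flagged} object has, in addition, complete flags $F^i_\bullet$ in the fibers at $o_i$, $i=1,2$. A system of \emph{weights} $c$ consists of rational numbers $c^i_1>\dots>c^i_r>c^i_1-1$. A subbundle determines the sets $S_i\subset\{1,\dots,r\}$ where its induced flags jump, and its slope is
\[
\Big(\chi(\E')+\sum_{i}\sum_{l\in S_i}c^i_l\Big)\Big/\rk\E'.
\]
Stability is defined by the usual inequality of slopes. The weights for which equality is numerically possible form a locally finite union of hyperplanes, the \emph{walls}; all other weights are \emph{generic}. For objects without flags, the slope is $\chi/\rk$, and generic means $\gcd(r,\chi)=1$.

\subsection{Description by quiver representations}\label{S:quiver}
We construct the moduli spaces using Kronecker modules, in the spirit of \cite{ACK}.

\begin{proposition}\label{prop:quiver}
In the generic case, the stable GPBs with given $r,\chi,k$, flagged or not, have a smooth projective moduli space (possibly empty).
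\end{proposition}

\begin{proof}
We treat the flagged case; otherwise omit the flags. Shift the weights so that $c^i_1=0$. Perturb the slope by replacing $\chi(\E)$ with $\chi(\E)+\epsilon|k|$, for a small rational $\epsilon>0$. In the generic case this does not affect stability. After twisting $E$, we may assume that the perturbed slope $\mu$ of $\E$ is positive.

A flagged GPB with $E$ globally generated is determined by the spaces
\[
V=H^0(E(-1)),\qquad W=H^0(E),\qquad Q_j,\qquad R^i_l=E_{o_i}/F^i_l,
\]
together with two maps $V\to W$, the maps $\varphi_j,\psi_j\colon W\to Q_j$, and the chains $W\to R^i_1\to\dots\to R^i_{r-1}$. This is a representation of an acyclic quiver with relations: each arrow out of $W$ kills the product of $V$ with the linear form vanishing at the corresponding point. On dimension vectors, put
\begin{equation}\label{eq:theta}
\vartheta=\mu\dim V+(1-\mu)\dim W-(1-\epsilon)\sum_j\dim Q_j-\sum_{i,l}(c^i_l-c^i_{l+1})\dim R^i_l .
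\end{equation}
A representation with $\vartheta=0$ is semistable if $\vartheta\le0$ on its subrepresentations.

Consider a semistable representation satisfying the relations. The Kronecker module $(V,W)$ has no preinjective summand: the arrows out of $W$ would kill it, and it would have $\vartheta\ge\mu>0$. It has no regular summand either: a submodule of dimension $(1,1)$ supported at a point generates a subrepresentation with $\vartheta>0$, because $1-\epsilon<1$ and $c^i_1-c^i_r<1$. So $(V,W)$ comes from a globally generated bundle $E$. By semistability, $V$ and $W$ generate the representation, which is therefore a flagged GPB.

Now take any flagged GPB. For a subsheaf $E'\subset E$, define $\vartheta(E')$ by \eqref{eq:theta}, using $\chi(E')-\mu\rk E'$ for the first two terms and the images of $E'$ in the others. Saturating $E'$ increases $\vartheta$, by the same two inequalities. A nonzero bundle without sections has $\chi-\mu\rk<0$, and this has two consequences. First, replacing $E'$ by the subsheaf generated by its sections increases $\vartheta$; in particular, $E$ is globally generated if the GPB is semistable. Second, a subrepresentation defines a map of bundles $E''\to E$ whose kernel has no sections, so passing to the image increases $\vartheta$. Hence (semi)stability of the GPB for the perturbed slope is equivalent to that of the representation.

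Projectivity now follows from King's theorem \cite{King}. Multiplication $V\to W$ by a nonzero linear form is injective, so the relations are independent, and the moduli space is smooth.
\end{proof}

\noindent\textbf{Notation:} For $\gcd(r,d)=1$, we write $\Ns_k$ for the moduli space of stable GPBs without flags, of rank $r$, type $k$ and $\chi=d+r(1-g)$.

\subsection{Notation: tautological classes}\label{S:taut}
Let $\E$ be a family of objects, with underlying bundle $E$.
\begin{itemize}[leftmargin=*]
\item We put $a_i=c_i(E_{o_1})$, $\kappa_i=\ch_i(R\Gamma(\E))$, and
\[
A(u)=\sum_{i=0}^r(-1)^ia_iu^{r-i},\qquad \A=\Q[a_1,\dots,a_r,\kappa_1,\kappa_2,\dots].
\]
\item On $C$, choose a symplectic basis $e_1,\dots,e_{2g}$ of $H^1(C)$, with $\int_Ce_je_{j+g}=1$. Let $b_i^h$ be the K\"unneth coefficient of $e_h$ in $c_i(E)$, and $B^h(u)=\sum_{i=1}^r(-1)^{i-1}b^h_iu^{r-i}$.
\item For flagged objects, $x_l=c_1(F^1_l/F^1_{l-1})$, so that $A(u)=\prod_l(u-x_l)$. We put $\Delta=\prod_{l<m}(x_m-x_l)$.
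\end{itemize}

By \cite{AB} and Grothendieck--Riemann--Roch, the cohomology of the stack of all bundles of given rank and degree on $C$ is freely generated by the $a_i$, the $b_i^h$ and $\kappa_1,\dots,\kappa_{r-1}$. The stack of GPBs of type $k$ is a product of Grassmann bundles over the stack of bundles on $\PP^1$. Its cohomology has the same description, with the exterior algebra on the $b_i^h$ replaced by the cohomology of these Grassmann bundles.

We evaluate such classes on a moduli space of stable objects by twisting the universal family with a $\Q$-line bundle so that $a_1=0$. In the generic case, every cohomology class of the moduli space arises in this way. Indeed, this cohomology is pure, and restriction from a smooth stack to an open substack is surjective in lowest weight.

\section{A comparison principle for integrals}\label{S:comp}

In this section we give a criterion for an integral in genus $g$ to equal an integral in genus $0$; see Proposition \ref{prop:comp}.

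Let $\X$ be the stack of all flagged objects of rank $r$ and Euler characteristic $\chi$. It has one component for $C$ and one for each type $k$. Put $R=H^*(\X)$. For generic $c$, let $I_c\colon R\to\Q$ be the sum, over all components, of the integrals over the moduli spaces of $c$-stable objects.

\subsection{Restriction to split objects}\label{S:split}
The rank-one objects with $\chi=0$ are parametrized by
\[
J_C=\mathrm{Pic}^{g-1}(C)\qquad\text{and}\qquad J_{\PP}=(\mathrm{pt}\sqcup\PP^1\sqcup\mathrm{pt})^g.
\]
Let $\mathcal L$ be the universal object, trivialized at $o_1$. Then $\ch R\Gamma(\mathcal L)=-\theta$ for a class $\theta$ of degree $2$. On $J_\PP$ we have $\theta=\sum_jc_1(Q_j)$. On $J_C$ we have $\theta=\sum_j\xi^j\eta^j$, where $\xi^j$ and $\eta^j$ are the coefficients of $e_j$ and $e_{j+g}$ in $c_1(\mathcal L)$.

Let $Y=J_C^r\sqcup J_\PP^r$. For $\mathbf n\in\Z^r$ with sum $\chi$ and a permutation $\pi\in\Sigma_r$, consider the family $\bigoplus_l\mathcal L_l(n_lo_1)$ on $Y$. We give it the coordinate flags, in the natural order at $o_1$ and in the order $\pi$ at $o_2$. This defines a map $Y\times B(\C^*)^r\to\X$, under which the $x_l$ become the equivariant parameters and
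\begin{equation}\label{eq:kappa}
\ch R\Gamma(\E)\longmapsto\sum_le^{x_l}(n_l-\theta_l).
\end{equation}
Let $\nu$ be the moving part of the pulled-back tangent complex of $\X$. For $\phi\in R$, define
\[
Z_{\mathbf n,\pi}(\phi)=\int_Y\frac{\phi\cdot\exp(\sum_ly_l\theta_l)}{e(\nu)}\ \in\ \Q[y_1,\dots,y_r,x_1,\dots,x_r,\Delta^{-1}].
\]

Let us compute $e(\nu)$. On $C$, the complex $R\Gamma(\mathcal L_l(n_lo_1)^{-1}\otimes\mathcal L_m(n_mo_1))$ has Euler class
\[
(x_m-x_l)^{n_m-n_l+1-g}\exp\big(-\theta_{lm}/(x_m-x_l)\big),
\]
where $\theta_{lm}=\theta_{ml}$ is the pullback of the theta class by the difference map. The exponentials cancel in the product over $l\neq m$. On $\PP^1$ there are no exponentials, but $\nu$ also contains the normal bundle $\nu_{\mathrm{Gr}}$ of $J_\PP^r$, viewed as the fixed locus in the union of the products of Grassmannians. The two flags contribute $\mathrm{sgn}(\pi)\Delta^2$ to $e(\nu)$. Thus
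\begin{equation}\label{eq:euler}
e(\nu)=\pm\,\mathrm{sgn}(\pi)\,\Delta^{2g}\ \text{ on }J_C^r,\qquad e(\nu)=\pm\,\mathrm{sgn}(\pi)\,e(\nu_{\mathrm{Gr}})\ \text{ on }J_\PP^r.
\end{equation}
The signs depend only on the component of $\X$, because the degrees $d_l$ of the summands satisfy $\sum_{l<m}(d_m-d_l)\equiv(r-1)\sum_l d_l$ modulo $2$.

\subsection{Wall-crossing and the Hecke correspondence}
Let $K\subset R$ be the common kernel of all the maps $Z_{\mathbf n,\pi}$. By \eqref{eq:kappa}, multiplication by $\kappa_i$ acts on $Z_{\mathbf n,\pi}(\phi)$ as a differential operator in $y$. Hence $K$ is stable under multiplication by $\A$ and by the Chern classes of the flags. Clearly, $(x_r-x_1)\phi\in K$ implies $\phi\in K$.

\begin{proposition}\label{prop:comp}
For all generic weights $c$, the functional $I_c$ vanishes on $K$.
\end{proposition}

\begin{proof}
We use induction on $r$. For $r=1$, the integral $I_c(\phi)$ is the value of $Z(\phi)$ at $x=y=0$. Let $r\ge2$.

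\emph{Step 1: the restriction of $I_c$ to $K$ does not depend on $c$.} Let $c_\pm$ lie on the two sides of a general point of a wall. The wall determines the ranks $r',r''$, the Euler characteristics, and the generic weights $c',c''$ of the two stable factors of a strictly semistable object. Let $R',R''$ be the corresponding rings. For GPBs, the perturbation by $\epsilon$ splits the wall into nearby parallel hyperplanes, and we cross all of them. This accounts for all decompositions $k=k'+k''$.

Each crossing is a variation of GIT quotient of a smooth variety, by \cite[\S7]{Th1} on $C$ and by \S\ref{S:quiver} on $\PP^1$. The strictly polystable points are the sums $\E'\oplus\E''$. Their stabilizer modulo scalars is $\C^*$, acting with weights $\pm1$ on the normal space $\nu_z=\mathrm{Ext}^1(\E',\E'')\oplus\mathrm{Ext}^1(\E'',\E')$. The wall-crossing formula (see \cite{GK,Th1,SzT}) therefore reads
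\begin{equation}\label{eq:wall}
I_{c_+}(\phi)-I_{c_-}(\phi)=\pm\Res_z\,(I_{c'}\otimes I_{c''})\big(\phi_z/e(\nu_z)\big),
\end{equation}
where the sign depends only on the direction of crossing. Here $\phi_z$ is the value of $\phi$ on $\E'\oplus\E''$ after the Chern roots of the summands are shifted by $r''z/r$ and $-r'z/r$. We regard $\nu_z$ as a virtual bundle on the product of the two stacks. Then $\phi_z/e(\nu_z)$ lies in $(R'\otimes R'')((z^{-1}))$; we set it to zero where the two summands live on different curves.

By multiplicativity of Euler classes, applying $Z_{\mathbf n',\pi'}\otimes Z_{\mathbf n'',\pi''}$ to $\phi_z/e(\nu_z)$ gives the expansion at $z=\infty$ of some $Z_{\mathbf n,\pi}(\phi)$, with the $x_l$ shifted as above. So for $\phi\in K$, all coefficients of $\phi_z/e(\nu_z)$ lie in $K'\otimes R''+R'\otimes K''$, and \eqref{eq:wall} vanishes by induction. We write $I$ for the common restriction of the $I_c$ to $K$.

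\emph{Step 2: symmetries.} The group $\Sigma_r$ acts on $R$, permuting the $x_l$ and fixing the other generators. It preserves $K$, as one sees by relabeling the summands in \S\ref{S:split}. The equation of every wall involves the weights at $o_2$, so the hyperplane $c^1_l=c^1_{l+1}$ has points lying on no wall. Near such a point, stability does not depend on $F^1_l$, and the moduli spaces are $\PP^1$-bundles. Integration along the fiber is a divided difference, so $I_c$ changes sign under the transposition $(l\ \,l+1)$. Thus $I$ is anti-invariant under $\Sigma_r$.

The Hecke transformation $E\mapsto\ker(E\to E_{o_1}/F^1_{r-1})$ identifies $\X$ with the stack for $\chi-1$. It preserves stability if $c^1$ is replaced by $(c^1_r+1,c^1_1,\dots,c^1_{r-1})$. The new flag has Chern roots $x_r,x_1,\dots,x_{r-1}$, the new class $\kappa_i$ is $\kappa_i-x_r^i/i!$, and the other generators are unchanged. Let $s_0$ be the automorphism of $R$ transposing the first two roots of the new flag. Then $\tau=(1\ r)\circ s_0$ fixes all generators except the $\kappa_i$, and $\tau(\kappa_i)=\kappa_i+(x_r^i-x_1^i)/i!$.

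By \eqref{eq:kappa} and \eqref{eq:euler}, composing $Z_{\mathbf n,\pi}$ with $\tau$ replaces $\mathbf n$ by $\mathbf n+(-1,0,\dots,0,1)$. So $\tau$ and $s_0$ preserve $K$. The functional $I$ changes sign under both $s_0$ and $(1\ r)$, hence $I\circ\tau=I$.

\emph{Step 3: vanishing.} We have $\log\tau=(x_r-x_1)D$, where
\[
D=\sum_{i=1}^{r-1}\frac{x_r^i-x_1^i}{i!\,(x_r-x_1)}\frac{\partial}{\partial\kappa_i}
\]
is a locally nilpotent derivation with $D\kappa_1=1$. Since $\log\tau$ preserves $K$, so does $D$. Moreover $DK=K$, because
\[
\phi=D\sum_{n\ge0}\frac{(-1)^n}{(n+1)!}\,\kappa_1^{n+1}D^n\phi .
\]
As $I\circ\log\tau=0$, it follows that $I$ vanishes on $(x_r-x_1)K$. For $\phi\in K$, the difference $\phi-(1\ r)\phi$ is divisible by $x_r-x_1$, and the quotient lies in $K$. Hence $2I(\phi)=I(\phi-(1\ r)\phi)=0$.
\end{proof}

\section{An isomorphism between $\bigoplus_kH^*(\Ns_k)$ and $H^*(\Mt_d(r))$}\label{S:iso}

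Throughout this section $\gcd(r,d)=1$. We match the generators on the two sides and then compare their intersection numbers. The outcome is Theorem \ref{Thm:iso}.

\subsection{Schur polynomials and odd classes}\label{S:clifford}
Write $\Q[a]=\Q[a_1,\dots,a_r]$. With exterior and tensor products taken over this ring, put
\[
\Sk_k=\bigotimes_{j=1}^g\Lambda^{k_j}\big(\Q[a][u]/(A(u)^2)\big).
\]
Let $P=\bigotimes_jP_{j,1}\wedge\dots\wedge P_{j,k_j}\in\Sk_k$. We attach to $P$ one class on each curve. On $\PP^1$, let $u_{j,1},\dots,u_{j,k_j}$ be the Chern roots of $Q_j$, and set
\[
\sfs(P)=\prod_j\frac{\det\big(P_{j,i}(u_{j,m})\big)_{i,m}}{\det\big(u_{j,m}^{\,i-1}\big)_{i,m}}.
\]

On $C$, we use operators on $\Q[a]\otimes\Lambda[b_i^h]$. Write a polynomial $f(u)$ as $f_0+Af_1$ with $\deg f_0<r$, and define
\[
\Psi_j(f)=\partial_j(f_0)+\Res_u\frac{f_1(u)B^j(u)}{A(u)}.
\]
Here $\partial_j(f_0)$ is the odd $\Q[a]$-linear derivation which sends $B^{j+g}(u)$ to $f_0(u)$ and kills the other $B^h(u)$. The second term acts by left multiplication. These operators anticommute and depend only on $f$ modulo $A^2$. Set
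\[
\sfb(P)=\Big(\prod_{j=1}^g\Psi_j(P_{j,1})\cdots\Psi_j(P_{j,k_j})\Big)\,\Omega,\qquad\text{where }\ \Omega=\prod_{j=1}^gb_1^{j+g}\cdots b_r^{j+g}.
\]

For $0\le i<r$ we have $\Psi_j(u^i)=\pm\partial/\partial b^{j+g}_{r-i}$, while $\Psi_j(u^iA)$ is $\pm b^j_{i+1}$ plus a combination of $b^j_1,\dots,b^j_i$. Hence
\begin{equation}\label{eq:biso}
\sfb\colon\bigoplus_k\Sk_k\longrightarrow\Q[a]\otimes\Lambda[b_i^h]
\end{equation}
is an isomorphism. Since $\Omega$ has degree $gr^2$ and $\Psi_j(u^i)$ has degree $2i-2r+1$, we have $\deg\sfb(P)=\deg\sfs(P)+\sum_j(r-k_j)^2$.

\subsection{Comparison of the pairings}
Let $\dagger$ be the $\Q[a]$-linear involution of $\Q[a]\otimes\Lambda[b^h_i]$ which reverses the order of factors and exchanges $b_i^j$ with $b_i^{j+g}$.

\begin{theorem}\label{Thm:iso}
Let $\gcd(r,d)=1$.
\begin{enumerate}[label=(\roman*)]
\item For $\alpha\in\A$, $P\in\Sk_k$ and $P'\in\Sk_{k'}$, we have
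\[
\int_{\Mt_d(r)}\alpha\,\sfb(P)^\dagger\,\sfb(P')=\pm\,\delta_{kk'}\int_{\Ns_k}\alpha\,\sfs(P)\,\sfs(P'),
\]
with a sign depending only on $g,r,d,k$.
\item The rule $\alpha\,\sfs(P)\mapsto\alpha\,\sfb(P)$ defines an isomorphism of graded $\A$-modules
\[
\iota\colon\bigoplus_kH^{*-\sum_j(r-k_j)^2}(\Ns_k)\xrightarrow{\ \simeq\ }H^*(\Mt_d(r)).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
For small generic weights, the flagged moduli spaces are flag bundles over $\Mt_d(r)$ and $\Ns_k$. Recall that $K$ is stable under $\A$ and under the flag classes. By Proposition \ref{prop:comp}, part (i) follows once we show that $Z_{\mathbf n,\pi}$ takes the same value on $\sfb(P)^\dagger\sfb(P')$ and on $\pm\delta_{kk'}\sfs(P)\sfs(P')$.

For $f=f_0+Af_1$, put $\mathsf p_l(f)=f_0(x_l)/A'(x_l)$ and $\mathsf q_l(f)=f_1(x_l)$, and define
\[
\langle f,h\rangle=\sum_l\big(\mathsf p_l(f)\mathsf q_l(h)+\mathsf q_l(f)\mathsf p_l(h)+y_l\,\mathsf p_l(f)\mathsf p_l(h)\big).
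\]
We claim that both values equal
\begin{equation}\label{eq:gram}
\pm\,\mathrm{sgn}(\pi)\,\delta_{kk'}\prod_j\det\big(\langle P_{j,i},P'_{j,m}\rangle\big)_{i,m}.
\end{equation}

We begin with $\PP^1$. Choose a polynomial $\Phi(u)$ over $\Q(x)[y]$ with $\Phi(x_l)=1$ and $\Phi'(x_l)=y_l$. On $J_\PP^r$, each Chern root of $Q_j$ is some $x_l$ plus a class of square zero. Hence $\prod_{j,m}\Phi(u_{j,m})$ restricts to $\exp(\sum_ly_l\theta_l)$. By \eqref{eq:euler} and the localization formula, our value is $\pm\mathrm{sgn}(\pi)$ times the equivariant integral of $\sfs(P)\sfs(P')\prod\Phi(u_{j,m})$ over the product of Grassmannians. On the Grassmannian of $n$-dimensional quotients of a space with Chern polynomial $A^2$, integration is given by
\[
F\longmapsto\frac1{n!}\Res_{u_1}\cdots\Res_{u_n}\frac{F\cdot\prod_{i\ne m}(u_i-u_m)}{\prod_iA(u_i)^2}.
\]
The integral is therefore $\pm\prod_j\det\big(\Res_u\Phi P_{j,i}P'_{j,m}/A^2\big)$. Finally, $\Res_uf_0h_0/A^2=0$ for degree reasons, so
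\[
\Res_u\frac{\Phi fh}{A^2}=\Res_u\frac{f_0h_1+f_1h_0}{A}+\sum_ly_l\frac{f(x_l)h(x_l)}{A'(x_l)^2}=\langle f,h\rangle .
\]
This gives \eqref{eq:gram}.

We turn to $C$. On $J_C^r$, the class $B^j(u)$ restricts to $\sum_l\xi^j_lA(u)/(u-x_l)$, and $B^{j+g}(u)$ to the same expression in the $\eta^j_l$. By Lagrange interpolation, $\Psi_j(f)$ and $\Omega$ become
\[
\Psi_j(f)=\sum_l\Big(\mathsf p_l(f)\frac{\partial}{\partial\eta^j_l}+\mathsf q_l(f)\,\xi^j_l\Big),\qquad\Omega=\pm\Delta^g\prod_{j,l}\eta^j_l .
\]
Extend $\dagger$ by $\xi^j_l\leftrightarrow\eta^j_l$, and consider the form $(\phi,\phi')=\int_{J_C^r}\exp(\sum_ly_l\theta_l)\,\phi^\dagger\phi'$. Integration by parts shows that $(\Psi_j(f)\phi,\phi')=(\phi,\Psi_j(f)^*\phi')$, where
\[
\Psi_j(f)^*=\sum_l\Big(\mathsf p_l(f)\Big(\frac{\partial}{\partial\xi^j_l}+y_l\,\eta^j_l\Big)+\mathsf q_l(f)\,\eta^j_l\Big).
\]
This operator kills $\Omega$, and its anticommutator with $\Psi_{j'}(h)$ is $\delta_{jj'}\langle f,h\rangle$. For $k=k'$, moving the adjoints to the right gives
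\[
(\sfb(P),\sfb(P'))=\prod_j\det\big(\langle P_{j,i},P'_{j,m}\rangle\big)\cdot(\Omega,\Omega),\qquad(\Omega,\Omega)=\pm\Delta^{2g}.
\]
If $k_j\neq k'_j$ for some $j$, the integral vanishes, since each term has different numbers of factors $\xi^j_\bullet$ and $\eta^j_\bullet$. Dividing by \eqref{eq:euler}, we obtain \eqref{eq:gram} again. This proves (i).

By \S\ref{S:taut} and \eqref{eq:biso}, the module $\bigoplus_k\A\otimes_{\Q[a]}\Sk_k$ maps onto both sides of (ii). By Poincar\'e duality and (i), the two kernels coincide.
\end{proof}

\section{A cell decomposition of $\Ns_k$}\label{S:cells}

From now on, $r\ge2$ and $\chi=1$. We identify $\Mt_1(r)$ with $\Mt_{1+r(g-1)}(r)$ by tensoring with $\mathcal O((g-1)o_1)$. We view points of $\Ns_k$ as stable representations $(V,W,Q_j)$, as in \S\ref{S:quiver}. No twist is needed, since $\mu=(1+\epsilon|k|)/r$ satisfies $0<\mu<1$. The purpose of this section is to find a basis of $H^*(\Ns_k)$; see Theorem \ref{Thm:cells}.

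\subsection{Notation: the Magnus order and marked trees}\label{S:trees}
Let $\Gamma$ be the free group on $\lambda_1,\dots,\lambda_g$.
\begin{itemize}[leftmargin=*]
\item By \cite{Mag}, the map $\lambda_j\mapsto1+X_j$ embeds $\Gamma$ in the group of noncommutative power series over $\Z$ with constant term $1$. List the nonconstant monomials by degree, and lexicographically within each degree, starting with $X_1,\dots,X_g$. Let $m_i(\gamma)$ be the coefficient of the $i$-th monomial in $\gamma$.
\item We order these series lexicographically by $(m_1,m_2,\dots)$. The order is invariant under left and right multiplication, and $\lambda_1>\dots>\lambda_g>1$.
\item Let $G_i$ be the ordered quotient of the group of series which retains only $m_1,\dots,m_i$. It is a central extension of $G_{i-1}$ by $\Z$. Fix $\ell$ such that the words of length at most $r$ have distinct images in $G=G_\ell$.
\item The Cayley graph of $\Gamma$ has edges $\{\gamma,\gamma\lambda_j\}$. By a \emph{tree} we mean a connected subgraph $T$ with $r$ vertices whose smallest vertex is $1$. For $\delta\in\Gamma$, let $\rho(\delta)$ be the number of vertices of $T$ smaller than $\delta$.
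\item A \emph{leg} of $T$ is a pair $(\gamma,\gamma')$ of adjacent vertices with $\gamma\in T$ and $\gamma'\notin T$. There are $2g+2(r-1)(g-1)$ legs. Among them are the \emph{bottom legs} $(1,\lambda_j^{-1})$ and the \emph{top legs} $(\gamma_+,\gamma_+\lambda_j)$, where $\gamma_+=\max T$.
\item A \emph{marked tree} $\TT=(T,L)$ is a tree with a set $L$ of legs. It is \emph{reduced} if $L$ contains all bottom legs and no top leg.
\item Let $n_\gamma$ be the number of marked legs at $\gamma\in T$. Let $D_j$ be the set of $\gamma\in\Gamma$ such that $\{\gamma,\gamma\lambda_j\}$ is an edge of $T$ or a marked leg. The \emph{type} of $\TT$ is $k=(|D_1|,\dots,|D_g|)$.
\end{itemize}

\subsection{Graded representations}
A \emph{$G_i$-grading} of a representation is a grading of $V$, $W$ and the $Q_j$ by $G_i$, such that $\psi_j$ sends degree $\gamma\lambda_j$ to degree $\gamma$ and the other arrows preserve degrees. A \emph{$G_i$-filtration} is defined in the same way, using increasing filtrations. We always normalize, by a left translation, so that the smallest degree occurring in $W$ is $1$.

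A marked tree defines a graded GPB $\E_\TT$ with $\chi=1$. Its bundle is the sum of the line bundles $E_\gamma=\mathcal O(n_\gamma)$, $\gamma\in T$. The space $Q_j$ has one line $Q_{j,\gamma}$ for each $\gamma\in D_j$. The maps $\varphi_j\colon(E_\gamma)_{p_j}\to Q_{j,\gamma}$ and $\psi_j\colon(E_{\gamma\lambda_j})_{q_j}\to Q_{j,\gamma}$ are nonzero whenever source and target are. Since $T$ is a tree, this determines $\E_\TT$ up to isomorphism.

\begin{lemma}\label{lem:fixed}
The stable $G$-graded GPBs with $\chi=1$ are exactly the $\E_\TT$.
\end{lemma}

\begin{proof}
Let $\E$ be stable and graded, with $E=\bigoplus E_\gamma$. It is indecomposable, so the set $T=\{\gamma:E_\gamma\neq0\}$ is connected. As $|T|\le r$, our choice of $\ell$ identifies $T$ and its neighbors with a subset of $\Gamma$.

Since $\dim W=1+|k|$, there is a nonzero $s=\sum s_\gamma\in W$ with $\varphi_js+\psi_js=0$ for all $j$. Let $S=\{\gamma:s_\gamma\ne0\}$. We have $\varphi_js_\gamma=-\psi_js_{\gamma\lambda_j}$. So the subrepresentation generated by the $s_\gamma$ meets $\bigoplus Q_j$ in at most one line for each edge joining two elements of $S$. There are at most $|S|-1$ such edges, so this subrepresentation has $\vartheta\ge1-\mu|S|$. Stability forces $|S|=r$. Thus $S=T$, and each $E_\gamma$ is a line bundle.

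On an edge of $T$, indecomposability forces $Q_{j,\gamma}$ to be a line receiving two nonzero maps. Mark the legs where $Q_{j,\gamma}\neq0$. The section $s_\gamma$ vanishes at the $n_\gamma$ points corresponding to the marked legs at $\gamma$, so $\deg E_\gamma\ge n_\gamma$. Since
\[
1=\chi(\E)=\sum_{\gamma\in T}(\deg E_\gamma+1-n_\gamma)-(r-1),
\]
equality holds for all $\gamma$, and $\E\simeq\E_\TT$.

Conversely, any subrepresentation of $\E_\TT$ has the same dimension vector as its associated graded. By the proof of Proposition \ref{prop:quiver}, it is then enough to test the subbundles $\bigoplus_{\gamma\in S}E_\gamma$ with $\emptyset\ne S\subsetneq T$. For these, $\chi$ is $|S|$ minus the number of edges of $T$ meeting $S$, so $\chi\le0$.
\end{proof}

\subsection{The cells}\label{S:BB}
Let $\Ns^{(i)}$ be the moduli space of stable $G_i$-graded representations of type $k$, so that $\Ns^{(0)}=\Ns_k$. The integer $m_i(\gamma\lambda_j)-m_i(\gamma)$ depends only on the image of $\gamma$ in $G_{i-1}$. Let $\zeta\in\C^*$ act on $\Ns^{(i-1)}$ by multiplying $\psi_j\colon W_{\gamma\lambda_j}\to Q_{j,\gamma}$ by this power of $\zeta$. This preserves the relations.

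We use the standard description of torus actions on quiver moduli \cite{Weist,BF}. The fixed locus is $\Ns^{(i)}$. The limit of a point as $\zeta\to\infty$ is its associated graded for a $G_i$-filtration refining the grading. In particular, every $\Ns^{(i)}$ is smooth and projective. By \cite{BB}, the points with limit in a given component of $\Ns^{(i)}$ form a bundle of affine spaces over that component.

Starting from $\E\in\Ns_k$ and taking $\ell$ successive limits $\E^{(1)},\dots,\E^{(\ell)}$, we obtain a $G$-filtration $F^0$ of $\E$. By Lemma \ref{lem:fixed}, its associated graded is some $\E_\TT$. Let $C_\TT\subset\Ns_k$ be the set of points leading to $\E_\TT$. It is an iterated bundle of affine spaces over a point.

To order the cells, we attach to any $G$-filtration $F$ the vector
\[
\omega(F)=(\omega_1,\dots,\omega_\ell),\qquad\omega_i=\sum_{\gamma}m_i(\gamma)\,\vartheta(\gr^F_\gamma\E),
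\]
and compare these vectors lexicographically. We say that $F$ has \emph{shape} $\TT$ if its graded dimensions are those of $\E_\TT$, and then write $\omega(\TT)$ for $\omega(F)$.

\begin{lemma}\label{lem:min}
For every $G$-filtration $F$ of $\E\in\Ns_k$ we have $\omega(F)\ge\omega(F^0)$, with equality only if $F=F^0$.
\end{lemma}

\begin{proof}
Suppose $F\ne F^0$, and let $i$ be the first index for which the induced $G_i$-filtrations differ. The first $i-1$ coordinates of $\omega$ then agree. Both $F$ and $F^0$ induce $\Z$-filtrations of $\E^{(i-1)}$, indexed by $m_i$, and each arrow shifts the two by the same amount. Hence
\[
\E_n=\bigoplus_{m\in\Z}\mathrm{im}\big(F_{\le m+n}\cap F^0_{\le m}\to\gr^{F^0}_m\big)
\]
is an increasing chain of subrepresentations of the stable representation $\E^{(i)}$. Comparing the two associated bigraded spaces and summing by parts, we get
\[
\omega_i(F)-\omega_i(F^0)=\sum_nn\,\vartheta(\E_n/\E_{n-1})=-\sum_n\vartheta(\E_n).
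\]
By stability, this is positive unless every $\E_n$ is $0$ or $\E^{(i)}$. In that case the two $\Z$-filtrations differ by a shift. The normalization makes the shift zero, contradicting the choice of $i$.
\end{proof}

Let $\Ns_{<\TT}\subset\Ns_k$ be the union of the cells $C_{\TT'}$ with $\omega(\TT')<\omega(\TT)$. The points admitting a filtration of shape $\TT$ form a closed set containing $C_\TT$. By Lemma \ref{lem:min}, this set lies in $C_\TT\cup\Ns_{<\TT}$, and over $C_\TT$ the filtration is unique. Thus the cells, added in order of increasing $\omega$, filter $\Ns_k$ by closed subsets. It follows that the classes $[\overline C_\TT]$ form a basis of $H^*(\Ns_k)$.

We say that a class has \emph{leading term} $\TT$ if it is a nonzero multiple of $[\overline C_\TT]$ plus a combination of classes of cells in $\Ns_{<\TT}$.

\begin{lemma}\label{lem:lead}
Let $Z$ be a closed subscheme of a smooth projective variety over $\Ns_k$. Suppose that $Z$ is obtained by taking successive zero loci of sections of vector bundles, or as the preimage of a subvariety of a smooth variety, and has expected dimension $\dim C_\TT$. Suppose also that $Z$ maps into $C_\TT\cup\Ns_{<\TT}$, and that its part over $C_\TT$ is nonempty and maps injectively. Then the push-forward of the refined intersection class of $Z$ has leading term $\TT$.
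\end{lemma}

\begin{proof}
The part of $Z$ over $C_\TT$ is open in $Z$, and by injectivity has dimension at most the expected one. So the intersection is proper there, and its multiplicities are positive \cite[Ch.~7]{Ful}. The rest of the class is supported over $\Ns_{<\TT}$.
\end{proof}

\subsection{Explicit classes}\label{S:sigma}
Let $\TT$ be a marked tree of type $k$. Assign to each Chern root $v$ of $V$, and $w$ of $W$, a \emph{position} $|v|,|w|\in T$, so that $n_\gamma$ roots of $V$ and $n_\gamma+1$ roots of $W$ have position $\gamma$. Label the Chern roots of $Q_j$ as $u_{j,\gamma}$, $\gamma\in D_j$. For $\delta\in\Gamma$, let $A_\delta(u)$ be the polynomial part of
\[
\prod_{|w|<\delta}(u-w)\Big/\prod_{|v|<\delta}(u-v);
\]
it is monic of degree $\rho(\delta)$. Summing over all such assignments and labelings, define
\begin{equation}\label{eq:sigma}
\sigma_\TT=\sum\frac{\displaystyle\prod_{|v|<|w|}(w-v)^2\ \prod_{j=1}^g\prod_{\gamma\in D_j}A_\gamma(u_{j,\gamma})\,A_{\gamma\lambda_j}(u_{j,\gamma})}{\displaystyle\prod_{|v|<|v'|}(v'-v)\prod_{|w|<|w'|}(w'-w)\ \prod_{j=1}^g\prod_{\gamma<\gamma'}(u_{j,\gamma'}-u_{j,\gamma})}.
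\end{equation}
This is a polynomial, symmetric in each group of variables.

\begin{theorem}\label{Thm:cells}
The class $\sigma_\TT\in H^*(\Ns_k)$ has leading term $\TT$. In particular, the classes $\sigma_\TT$, for $\TT$ of type $k$, form a basis of $H^*(\Ns_k)$.
\end{theorem}

\begin{proof}
Over $\Ns_k$, take the product of the flag bundles of $V$, $W$ and the $Q_j$ with the graded dimensions of $\E_\TT$. The filtrations of shape $\TT$ form a closed subscheme $Z$, which we cut out in stages.

First require the two maps $V\to W$ to preserve the flags. This is the zero locus of a section of a bundle with Euler class $\prod_{|v|<|w|}(w-v)^2$. On this locus, the cokernel of multiplication $V_{<\delta}\to W_{<\delta}$ by a nonzero linear form is a vector bundle with Chern polynomial $A_\delta$. Next, for $\gamma\in D_j$ in decreasing order, require the maps
\[
\varphi_j\colon W_{<\gamma}\to Q_{j,\le\gamma}/Q_{j,<\gamma},\qquad\psi_j\colon W_{<\gamma\lambda_j}\to Q_{j,\le\gamma}/Q_{j,<\gamma}
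\]
to vanish. They are well defined by the conditions already imposed, and they factor through the cokernels above by the relations. The Euler class at this stage is thus $A_\gamma(u_{j,\gamma})A_{\gamma\lambda_j}(u_{j,\gamma})$. By the Gysin formula for flag bundles, the refined class of $Z$ pushes forward to $\sigma_\TT$.

It remains to check the expected dimension, so that Lemma \ref{lem:lead} applies. The tangent space of $\Ns_k$ at $\E_\TT$ is the middle cohomology of the complex
\[
\mathrm{End}\,V\oplus\mathrm{End}\,W\oplus\bigoplus_j\mathrm{End}\,Q_j\to\Hom(V,W)^{2}\oplus\bigoplus_j\Hom(W,Q_j)^{2}\to\bigoplus_j\Hom(V,Q_j)^{2}.
\]
The kernel of the first map consists of the scalars, and the second map is onto. The complex is $G$-graded: a component from degree $\gamma$ (or $\gamma\lambda_j$, in the terms belonging to $\psi_j$) to degree $\gamma'$ has degree $\gamma'\gamma^{-1}$. The part whose degree is trivial in $G_{i-1}$ is tangent to $\Ns^{(i-1)}$. Within it, the part with $m_i<0$ is tangent to the fiber of the $i$-th affine bundle. So the codimension of $C_\TT$ is the dimension of the part of degree $>1$. Counting this part in the three terms gives exactly the degree of the polynomial \eqref{eq:sigma}.
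\end{proof}

For a tree $T$ and a leg $e=(\gamma,\gamma')$, put
\begin{equation}\label{eq:stat}
\begin{aligned}
s(T)&=(g-1)r^2+r+\sum_{\text{edges }\{\delta,\delta'\}\text{ of }T}\big(2\rho(\delta)+2\rho(\delta')+1-2r\big),\\
s(e)&=2\rho(\gamma')-2\rho(\gamma)-1.
\end{aligned}
\end{equation}
Note that $s(e)=1$ for top legs and $s(e)=-1$ for bottom legs. The polynomial \eqref{eq:sigma} has degree
\[
\sum_{\gamma\in T}n_\gamma\big(r-1-2\rho(\gamma)\big)-\binom r2+\sum_j\Big(\sum_{\gamma\in D_j}\big(\rho(\gamma)+\rho(\gamma\lambda_j)\big)-\binom{k_j}2\Big).
\]
Doubling this and adding $\sum_j(r-k_j)^2$, we obtain the cohomological degree
\begin{equation}\label{eq:deg}
\deg\iota(\sigma_\TT)=s(T)+\sum_{e\in L}s(e).
\end{equation}

\section{The main result and its relation to Thaddeus's work}\label{S:main}

Theorems \ref{Thm:iso} and \ref{Thm:cells} give a basis of $H^*(\Mt_1(r))$. By \cite[\S9]{AB}, we have $H^*(\Mt_1(r))\simeq H^*(\Ms_1(r))\otimes H^*(\mathrm{Jac}\,C)$, and restriction to $\Ms_1(r)$ is the quotient by the ideal $(b_1^1,\dots,b_1^{2g})$. To fix the determinant, we need to see how these $2g$ classes act on the cells.

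\subsection{The classes of degree one}

\begin{proposition}\label{prop:hecke}
Let $\TT$ be a marked tree.
\begin{enumerate}[label=(\roman*)]
\item If the $j$-th top leg is unmarked and $\TT^+$ is obtained by marking it, then $\iota^{-1}(b_1^j\cdot\iota[\overline C_\TT])$ has leading term $\TT^+$.
\item If the $j$-th bottom leg is marked and $\TT^-$ is obtained by unmarking it, then $\iota^{-1}(b_1^{j+g}\cdot\iota[\overline C_\TT])$ has leading term $\TT^-$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $k^+$ be obtained from $k$ by increasing $k_j$ by one. Let $\mathcal H^p$ be the space of pairs consisting of $\E\in\Ns_{k^+}$ and a hyperplane $Q'_j\subset Q_j$ containing the image of $\psi_j$. Such a pair defines a GPB $\E'\subset\E$ of type $k$, whose bundle $E'$ is the kernel of $E\to E_{p_j}\to Q_j/Q'_j$. It has $\chi=1$, and it is stable because its subsheaves are subsheaves of $E$. So $\mathcal H^p$ is a correspondence between $\Ns_k$ and $\Ns_{k^+}$. Define $\mathcal H^q$ by exchanging the roles of $p_j$ and $q_j$.

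The stack of such pairs is a tower of Grassmann bundles over the stack of bundles on $\PP^1$. Hence $\mathcal H^p$ and $\mathcal H^q$ are smooth, of codimension $r$ in the bundle of hyperplanes of $Q_j$. There they are zero loci, with class $A(u)$, where $u=c_1(Q_j/Q_j')$. The classes in $\A$ agree on $\E$ and $\E'$. By the Gysin formula and Laplace expansion, both correspondences send $\alpha\,\sfs(P)$ to $\pm\alpha\,\sfs(A\wedge P)$, the wedge being taken in the $j$-th factor. Since $\Psi_j(A)=b_1^j$, they act as $\pm b_1^j$ under $\iota$. By Theorem \ref{Thm:iso}(i), their transposes act as $\pm b_1^{j+g}$.

We apply Lemma \ref{lem:lead} to the preimage of $\overline C_\TT$ in $\mathcal H^p$ for (i), and in $\mathcal H^q$ for (ii). The expected dimensions are correct by \eqref{eq:deg}. The pairs $\E_\TT\subset\E_{\TT^+}$ and $\E_{\TT^-}\subset\E_\TT$ give nonemptiness. In both cases $V'\subset V$ and $W'\subset W$ are hyperplanes.

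(i) Let $\E'\in\overline C_\TT$, and choose a filtration of $\E'$ of shape $\TT$. Extend it to $\E$ by placing $V/V'$, $W/W'$ and $Q_j/Q_j'$ in degree $\gamma_+$. This is compatible with the arrows: we have $Q_{j,\le\gamma_+}=Q_j$, and every arrow out of $W$ other than $\varphi_j$ has the same image on $W$ as on $W'$. The new filtration has shape $\TT^+$, so $\E\in C_{\TT^+}\cup\Ns_{<\TT^+}$. If $\E\in C_{\TT^+}$, this filtration is $F^0$, and $Q'_j=Q_{j,<\gamma_+}$ is determined by $\E$.

(ii) Let $\E\in\overline C_\TT$, choose a filtration of shape $\TT$, and let $F'$ be the induced filtration of $\E'$. Let $\gamma_1,\gamma_2$ and $\gamma_3\lambda_j^{-1}$ be the degrees of the lines $V/V'$, $W/W'$ and $Q_j/Q'_j$ in the quotient filtration. One of the maps $V/V'\to W/W'$ is nonzero, and so is $\psi_j\colon W/W'\to Q_j/Q'_j$. As $\lambda_j^{-1}$ is the smallest element of $D_j$, we get $1\le\gamma_3\le\gamma_2\le\gamma_1$. The filtration $F'$ is normalized, because $\dim W_{\le1}=n_1+1\ge2$.

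If $\gamma_1=1$, then $F'$ has shape $\TT^-$. Otherwise, let $i$ be the first index with $m_i(\gamma_1)\neq0$. Then $0\le m_i(\gamma_3)\le m_i(\gamma_2)\le m_i(\gamma_1)$. The first $i-1$ coordinates of $\omega(F')-\omega(\TT^-)$ vanish, and the $i$-th is
\[
-\mu\,m_i(\gamma_1)-(1-\mu)\,m_i(\gamma_2)+(1-\epsilon)\,m_i(\gamma_3)<0.
\]
By Lemma \ref{lem:min}, we have $\E'\in C_{\TT^-}\cup\Ns_{<\TT^-}$ in either case.

If $\E'\in C_{\TT^-}$, then $\gamma_1=\gamma_2=1$ and $F'=F^0$. Let $E_1'\subset E'$ be the line bundle generated by $W'_{\le1}$. Then $W_{\le1}$ generates $E_1'(q_j)$, and $E=E'+E_1'(q_j)$. The kernel of $E_{p_j}\oplus E_{q_j}\to Q_j$ is the image of the corresponding kernel for $\E'$. Thus $\E'$ determines the pair.
\end{proof}

\subsection{The main result}
For a marked tree $\TT$, put $\beta_\TT=\iota(\sigma_\TT)$. This is an explicit polynomial in the Atiyah--Bott classes, computed as follows. In $K$-theory we have $W=R\Gamma(\E)+\sum_jQ_j$ and $V=W-E_{o_1}$. So in \eqref{eq:sigma} we substitute
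\[
\sum_ww^i=i!\,\kappa_i+\sum_{j,m}u_{j,m}^i,\qquad\sum_vv^i=\sum_ww^i-i!\ch_i(E_{o_1}).
\]
We then expand the result in products $\sfs(P)$ of Schur polynomials of the $Q_j$, and replace each $\sfs(P)$ by the class $\sfb(P)$ of \S\ref{S:clifford}.

\begin{theorem}\label{Thm:main}
Let $g\geq2$ and $r\ge2$.
\begin{enumerate}[label=(\roman*)]
\item The classes $\beta_\TT$, for all marked trees $\TT$, form a homogeneous basis of $H^*(\Mt_1(r))$. With the notation \eqref{eq:stat}, the Poincar\'e polynomial is
\begin{equation}\label{eq:poinc}
P_t(\Mt_1(r))=\sum_Tt^{s(T)}\prod_{e\text{ leg of }T}\big(1+t^{s(e)}\big).
\end{equation}
\item The restrictions of the classes $\beta_\TT$, for reduced $\TT$, form a basis of $H^*(\Ms_1(r))$. Their number is given by \eqref{eq:total}.
\item Let $z\in H^2(\Ps_0(r))$ be a relative hyperplane class of the $\PP^{r-1}$-bundle $\Ps_0(r)\to\Ms_1(r)$ of \cite[\S3.1]{FT}. The classes $z^i\beta_\TT$, for $0\le i<r$ and reduced $\TT$, form a basis of $H^*(\Ps_0(r))$.
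\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) follows from Theorem \ref{Thm:iso}, Theorem \ref{Thm:cells} and \eqref{eq:deg}.

If $\TT$ is not reduced, then by Proposition \ref{prop:hecke} the ideal $(b_1^1,\dots,b_1^{2g})$ contains the image under $\iota$ of a class with leading term $\TT$. If $\TT$ is reduced, then $\sigma_\TT$ has leading term $\TT$. By induction on $\omega(\TT)$ within each type, the $\beta_\TT$ with $\TT$ reduced span the quotient $H^*(\Ms_1(r))$. Their number is $4^{-g}\dim H^*(\Mt_1(r))=\dim H^*(\Ms_1(r))$, so they form a basis.

The subtrees of the Cayley graph containing $1$ have generating function $q(1+v)^{2g}$, where $v=q(1+v)^{2g-1}$. By Lagrange inversion, $\frac{g}{(g-1)r+1}\binom{(2g-1)r}{r-1}$ of them have $r$ vertices. Each tree $T$ has $r$ translates containing $1$, and $4^{(r-1)(g-1)}$ reduced markings. This gives \eqref{eq:total} and proves (ii). Part (iii) is the projective bundle formula.
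\end{proof}

\begin{corollary}\label{cor:IH}
Let $S(n)$ be the coefficient of $v^{n-1}$ in $(2+v)^{(2g-1)n}/(1+v)$, and let $\boldsymbol\mu$ be the M\"obius function. Then
\[
\dim IH^*(\Mt_0(r))=\frac2{r^2}\sum_{m\mid r,\ m\text{ odd}}\boldsymbol\mu(m)\,S(r/m).
\]
\end{corollary}

\begin{proof}
Let $IP_t$ denote the intersection Poincar\'e polynomial, and put
\[
F_r(t)=(-t)^{(1-g)r^2}P_{-t}(\PP^{r-1})\,IP_{-t}(\Mt_0(r)).
\]
Felisetti, Szenes and Trapeznikova \cite{FST} (cf. \cite{MR}) prove that
\[
1+\sum_{r\ge1}(-t)^{(1-g)r^2}P_{-t}(\PP^{r-1})P_{-t}(\Mt_1(r))\,q^r=\exp\sum_{m,r\ge1}\frac{F_r(t^m)\,q^{mr}}m .
\]
At $t=1$ the left-hand side is $1$, so $F_r(1)=0$ for all $r$. Now set $t=-1$, and let $v=q(2+v)^{2g-1}$. By \eqref{eq:poinc}, which also holds for $r=1$, the left-hand side is $1+q(2+v)^{2g}=(1+v)^2$. Taking logarithms and applying Lagrange inversion, we get
\[
\sum_{m\mid n,\ m\text{ odd}}(n/m)^2\dim IH^*(\Mt_0(n/m))=2S(n).
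\]
M\"obius inversion completes the proof.
\end{proof}

\subsection{Relation to Thaddeus's work}
For $r=2$ the trees are the edges $\{1,\lambda_j\}$, $1\le j\le g$. Apart from its top and bottom legs, such a tree has two legs with $s(e)=\pm3$ for each $i<j$, and two legs with $s(e)=\pm1$ for each $i>j$. Theorem \ref{Thm:main} gives
\[
P_t(\Ms_1(2))=\sum_{j=1}^g(1+t^3)^{2j-2}(t+t^2)^{2g-2j}=\frac{(1+t^3)^{2g}-t^{2g}(1+t)^{2g}}{(1-t^2)(1-t^4)}.
\]
The right-hand side is the formula of Harder and Narasimhan. The middle expression is what one obtains by iterating the recursion in the genus which comes from Thaddeus's perfect Morse function \cite{Th2}.

For $r=3$ and $g=2$ there are six trees. The trees $\{1,\lambda_2,\lambda_2^2\}$ and $\{1,\lambda_1,\lambda_1^2\}$ contribute $(1+t^3)^2(1+t^5)^2$ and $t^6(1+t)^4$ to $P_t(\Ms_1(3))$. The trees
\[
\{1,\lambda_2,\lambda_1\},\quad\{1,\lambda_2,\lambda_2\lambda_1\},\quad\{1,\lambda_1,\lambda_1\lambda_2\},\quad\{1,\lambda_1\lambda_2^{-1},\lambda_1\}
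\]
contribute $(1+t)^2(1+t^3)^2$ times $t^2,t^4,t^4$ and $t^6$, respectively. The sum is
\[
1+t^2+4t^3+3t^4+8t^5+9t^6+12t^7+20t^8+12t^9+\dots+t^{16},
\]
in agreement with the recursion of \cite{HN,AB}.

\begin{thebibliography}{99}
\bibitem{HN} G. Harder and M. S. Narasimhan, On the cohomology groups of moduli spaces of vector bundles on curves, \emph{Math. Ann.} 212 (1975).
\bibitem{AB} M. F. Atiyah and R. Bott, The Yang--Mills equations over Riemann surfaces, \emph{Philos. Trans. Roy. Soc. London A} 308 (1983).
\bibitem{Zag2} D. Zagier, Elementary aspects of the Verlinde formula and of the Harder--Narasimhan--Atiyah--Bott formula, \emph{Israel Math. Conf. Proc.} 9 (1996).
\bibitem{JK} L. Jeffrey and F. Kirwan, Intersection theory on moduli spaces of holomorphic bundles of arbitrary rank on a Riemann surface, \emph{Ann. of Math.} 148 (1998).
\bibitem{EK} R. Earl and F. Kirwan, Complete sets of relations in the cohomology rings of moduli spaces of holomorphic bundles and parabolic bundles over a Riemann surface, \emph{Proc. London Math. Soc.} 89 (2004).
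\bibitem{Bar} V. Baranovsky, Cohomology ring of the moduli space of stable vector bundles with odd determinant, \emph{Izv. Ross. Akad. Nauk Ser. Mat.} 58 (1994).
\bibitem{KN} A. King and P. Newstead, On the cohomology ring of the moduli space of rank 2 vector bundles on a curve, \emph{Topology} 37 (1998).
\bibitem{ST} B. Siebert and G. Tian, Recursive relations for the cohomology ring of moduli spaces of stable bundles, \emph{Turkish J. Math.} 19 (1995).
\bibitem{Zag1} D. Zagier, On the cohomology of moduli spaces of rank two vector bundles over curves, in \emph{The moduli space of curves}, Progr. Math. 129 (1995).
\bibitem{Kiem} Y.-H. Kiem, Intersection cohomology of representation spaces of surface groups, \emph{Internat. J. Math.} 17 (2006).
\bibitem{FT} C. Felisetti and O. Trapeznikova, Intersection theory on singular moduli spaces of vector bundles: a parabolic approach, arXiv:2603.01946.
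\bibitem{Bh} U. Bhosle, Generalised parabolic bundles and applications to torsionfree sheaves on nodal curves, \emph{Ark. Mat.} 30 (1992).
\bibitem{NR} M. S. Narasimhan and T. R. Ramadas, Factorisation of generalised theta functions I, \emph{Invent. Math.} 114 (1993).
\bibitem{SzT} A. Szenes and O. Trapeznikova, The parabolic Verlinde formula: iterated residues and wall-crossings, \emph{Geom. Topol.} 28 (2024).
\bibitem{Weist} T. Weist, Localization in quiver moduli spaces, \emph{Represent. Theory} 17 (2013).
\bibitem{Rei} M. Reineke, Cohomology of noncommutative Hilbert schemes, \emph{Algebr. Represent. Theory} 8 (2005).
\bibitem{Fr} H. Franzen, On cohomology rings of non-commutative Hilbert schemes and CoHa-modules, \emph{Math. Res. Lett.} 23 (2016).
\bibitem{BN} H. Boden and A. Nicas, Universal formulae for $SU(n)$ Casson invariants of knots, \emph{Trans. Amer. Math. Soc.} 352 (2000).
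\bibitem{ACK} L. \'Alvarez-C\'onsul and A. King, A functorial construction of moduli of sheaves, \emph{Invent. Math.} 168 (2007).
\bibitem{King} A. King, Moduli of representations of finite-dimensional algebras, \emph{Quart. J. Math.} 45 (1994).
\bibitem{Th1} M. Thaddeus, Geometric invariant theory and flips, \emph{J. Amer. Math. Soc.} 9 (1996).
\bibitem{GK} V. Guillemin and J. Kalkman, The Jeffrey--Kirwan localization theorem and residue operations in equivariant cohomology, \emph{J. Reine Angew. Math.} 470 (1996).
\bibitem{Mag} W. Magnus, Beziehungen zwischen Gruppen und Idealen in einem speziellen Ring, \emph{Math. Ann.} 111 (1935).
\bibitem{BF} M. Boos and H. Franzen, Weight spaces and attracting sets for torus actions on quiver moduli, arXiv:2002.12049.
\bibitem{BB} A. Bia\l ynicki-Birula, Some theorems on actions of algebraic groups, \emph{Ann. of Math.} 98 (1973).
\bibitem{Ful} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
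\bibitem{FST} C. Felisetti, A. Szenes and O. Trapeznikova, Parabolic bundles and the intersection cohomology of moduli spaces of vector bundles on curves, arXiv:2502.20327.
\bibitem{MR} S. Mozgovoy and M. Reineke, Intersection cohomology of moduli spaces of vector bundles over curves, arXiv:1512.04076.
\bibitem{Th2} M. Thaddeus, A perfect Morse function on the moduli space of flat connections, \emph{Topology} 39 (2000).
\end{thebibliography}

\end{document}
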